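\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\mino}{\mathfrak{m}}
\newcommand{\cen}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\cov}{cov}

\begin{document}

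\title{The discrete spherical maximal theorem on irrational lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete spherical maximal theorem of Magyar, Stein, and Wainger holds for every lattice in $\R^d$, $d\ge5$, in the sharp range $p>\frac d{d-2}$ and with no Diophantine condition. We also find the sharp range for thicker shells on every lattice and for much thinner shells on almost every lattice. As an application, we obtain a pointwise ergodic theorem for irrational ellipsoids, valid for all measure-preserving $\Z^d$-actions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Stein \cite{St} proved that the spherical maximal function on $\R^d$, $d\ge3$, is bounded on $L^p$ exactly when $p>\frac d{d-1}$. Its discrete counterpart is
\begin{equation}\label{I1}
\sup_{\ld\in\mathbb N}\ \ld^{1-\frac d2}\sum_{n\in\Z^d,\ |n|^2=\ld}|f(x-n)|,\qquad x\in\Z^d.
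\end{equation}
After Magyar \cite{Ma1} treated a dyadic range of $\ld$, the full operator was bounded by Magyar, Stein, and Wainger.

\begin{theorem}[\cite{MSW}]\label{THM:1}
Let $d\ge5$. The maximal operator \eqref{I1} is bounded on $\ell^p(\Z^d)$ if and only if $p>\frac d{d-2}$.
\end{theorem}

This theorem has been developed in many directions. There are an endpoint estimate \cite{Io}, sparse bounds \cite{KLM}, a second proof for $p=2$ \cite{LMNW}, and dimension-free bounds \cite{HNW}. There are also versions for other forms with integer coefficients \cite{Ma2,Hu} and for arithmetic spheres defined by integer parts \cite{ILMS}. All of these works average over level sets of an integer-valued function.

It is natural to ask whether Theorem \ref{THM:1} is a property of $\Z^d$ or of all lattices in $\R^d$. For a typical lattice, a sphere about the origin contains at most two lattice points, so the sphere has to be thickened. The radii occurring in \eqref{I1} near $R$ are spaced at distance about $R^{-1}$. The corresponding object for a general lattice is therefore a shell of radius $R$ and thickness $R^{-1}$.

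Already counting the lattice points in such shells is difficult. It is the lattice point problem for ellipsoids, which includes the Davenport--Lewis conjecture on gaps between values of irrational quadratic forms. It was solved by Bentkus and G\"otze \cite{BG1,BG2} for $d\ge9$ and by G\"otze \cite{Go} for $d\ge5$. A maximal theorem contains the sharp upper bound in this problem, as one sees by testing it on large cubes. To our knowledge, no such theorem was known for any irrational lattice.

\subsection{Maximal estimates on irrational lattices}
A linear change of variables replaces the lattice by $\Z^d$ and the squared length by a real quadratic form
\begin{equation}\label{I2}
Q(x)=\tfrac12\,x\cdot Mx,\qquad M=M^{T},\qquad C_0^{-1}\le M\le C_0 .
\end{equation}
We call $Q$ \emph{irrational} if it is not a real multiple of a form with integer coefficients. Fix $\delta>0$ and $a\ge0$. For real $\ld\ge1$, put
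\[
W_\ld=\delta\ld^{\frac{1-a}2},\qquad S_\ld=\{n\in\Z^d:\ |Q(n)-\ld|\le W_\ld\}.
\]
These are the lattice points in a shell of radius $R\sim\ld^{1/2}$, thickness $\sim R^{-a}$, and volume $\sim W_\ld\ld^{\frac d2-1}$.\footnote{The notation $X\les Y$ means $X\le CY$, and $X\sim Y$ means $X\les Y\les X$. Constants may depend on $d$, $p$, $a$, $\delta$, $C_0$, and on the auxiliary parameters $A$, $\eps$, $s$, $\psi$ below. They depend on $Q$ itself only when $a>1$ and in statements about limits.} Define
\[
\M_af(x)=\sup_{\ld\ge1}\ \frac1{W_\ld\,\ld^{\frac d2-1}}\sum_{n\in S_\ld}|f(x-n)|,
\qquad p_a=\frac d{d-1-a}.
\]
For $Q(n)=|n|^2$, $a=1$, and $\delta<\frac12$, this is comparable to \eqref{I1}. Our main result is the following.

\begin{theorem}\label{THM:2}
Let $0\le a\le1$ and $d>2(1+a)$. For every $Q$ as in \eqref{I2}, the operator $\M_a$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_a$. Its norm is bounded in terms of $d$, $p$, $a$, $\delta$, and $C_0$ only. Explicitly, this covers the following cases:
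\begin{itemize}
\item[(i)] $d\ge5$ and $a=1$, where $p_a=\frac d{d-2}$,
\item[(ii)] $d\ge4$ and $0\le a<1$,
\item[(iii)] $d=3$ and $0\le a<\frac12$.
\end{itemize}
\end{theorem}

Case (i) is Theorem \ref{THM:1} for an arbitrary lattice. It does not follow by approximating $Q$ with rational forms, because the denominators have to grow with $\ld$ and the known constants depend on them. Cases (ii) and (iii) connect the exponent of Theorem \ref{THM:1} with Stein's exponent, which is the case $a=0$.

For $Q(n)=|n|^2$, the total mass of the averages is unbounded if $a>1$. By Jacobi's four-square formula, it is also unbounded if $a=1$ and $d=4$. Thus case (i) cannot be extended in $a$ or in $d$ as a statement about all lattices. For a typical lattice, however, the shells may be much thinner.

\begin{theorem}\label{THM:3}
Let $d\ge5$. There is a set $\GG$ of irrational forms, containing almost every positive definite form and almost every positive definite diagonal form, with the following property. If $Q\in\GG$ and $1<a<\frac d2-1$, then $\M_a$ is bounded on $\ell^p(\Z^d)$ if and only if $p>p_a$.
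\end{theorem}

The condition $d>2(1+a)$ in both theorems says that $p_a<2$. We prove nothing beyond it. In particular, the case $a=1$, $d=4$ remains open for irrational forms.

Our starting point is the method used by Guo, Oh, and Wang \cite{GOW}, after Bourgain \cite{Bo1,Bo2}, for Strichartz estimates on irrational tori. For a diagonal form, they factor the Weyl sum and apply H\"older's inequality in time, which gives a mean value estimate independent of the arithmetic of the coefficients. To remove losses, they treat the large values separately, applying Weyl's inequality in one variable and the trivial bound in the others. We use both steps. For non-diagonal forms, the mean value estimate is due to G\"otze and Margulis \cite{Go,BGHM}.

The mean value estimate controls one dyadic range of $\ld$, and the main task is to sum over all ranges. Our major arcs are indexed by the rational forms $P$ that lie close to the line $\R Q$. This family depends on the Diophantine nature of $Q$ and changes with the scale. We bound the contribution of each $P$, over all scales at once, by a power of its Gauss sum, using a factorization in the spirit of \cite{MSW}. We then sum these powers uniformly in $Q$, without classifying the forms $P$: all $P$ with comparable denominators are visible at one auxiliary scale, where the mean value estimate applies.

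\subsection{A pointwise ergodic theorem}
Let $(\tau_n)_{n\in\Z^d}$ be a measure-preserving action on a probability space $(X,\mu)$. Magyar \cite{Ma2} proved that averages over the spheres $|n|^2=\ld$ converge almost everywhere for ergodic actions without nontrivial rational eigenvalues. Some restriction is needed: if $f\circ\tau_n=(-1)^{n_1+\dots+n_d}f$, then the average equals $(-1)^\ld f$. For irrational forms no restriction is needed.

\begin{theorem}\label{THM:4}
Let $d>2(1+a)$, and assume one of the following:
\begin{itemize}
\item[(i)] $a=1$ and $Q$ is irrational,
\item[(ii)] $0\le a<1$ and $Q$ is arbitrary,
\item[(iii)] $a>1$ and $Q\in\GG$.
\end{itemize}
Then $\#S_\ld\sim W_\ld\ld^{\frac d2-1}$ for large $\ld$. Moreover, for every action as above and every $f\in L^p(X)$ with $p>p_a$,
\[
\lim_{\ld\to\infty}\frac1{\#S_\ld}\sum_{n\in S_\ld}f(\tau_nx)=\mathbb E(f\,|\,\mathcal I)(x)\qquad\text{for almost every }x,
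\]
where $\mathcal I$ is the $\sigma$-algebra of invariant sets.
\end{theorem}

The assertion on $\#S_\ld$ in case (i) is G\"otze's theorem \cite{Go}.

\medskip

In Section \ref{SEC:2}, we reduce Theorems \ref{THM:2} and \ref{THM:3} to time integrals of Gaussian kernels and treat the parts that need only mean values. Section \ref{SEC:3} contains the analysis of the major arcs. Theorem \ref{THM:4} is proved in Section \ref{SEC:4}. Appendix \ref{SEC:A} gives a proof of the lattice estimate behind the mean value bound.

\section{Maximal estimates: Part 1}\label{SEC:2}

We write $e(y)=e^{2\pi iy}$, and $|\xi|_\T$ is the distance from $\xi$ to $\Z^d$. The Fourier transform on $\R^d$ is denoted by a hat, and $\F F(\xi)=\sum_{n\in\Z^d}F(n)e(-n\cdot\xi)$. Convolutions are taken on $\Z^d$. Sums and suprema in $N$ run over dyadic $N\ge1$. The letter $c$ denotes a small positive constant which may change from line to line.

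\subsection{Reduction to Gaussian kernels}
Let $B$ be a real quadratic form. Choose a linear map $V$ with $Q(Vz)=\frac12|z|^2$ and $B(Vz)=\frac12\sum_jy_jz_j^2$. We call $y_1,\dots,y_d$ the eigenvalues of $B$, and set
\[
\|B\|=\max_j|y_j|=\sup_{x\ne0}\frac{|B(x)|}{Q(x)},\qquad \jb B=(1+\|B\|^2)^{\frac12},\qquad \iota(B)=\prod_{j=1}^d(1+y_j^2)^{-\frac14}.
\]
The norm $\|B\|$ is comparable to the largest coefficient of $B$. For $L\ge1$, let
\[
\kappa_{L,B}(x)=L^{-d}e^{-2\pi Q(x/L)}\,e\big(B(x/L)\big).
\]
With $\zeta=V^T\xi$, we have $\ft\kappa_{L,B}(\xi)=|\det V|\prod_j(1-iy_j)^{-\frac12}\exp\big(-\pi L^2\zeta_j^2/(1-iy_j)\big)$. Hence
\begin{equation}\label{G1}
|\ft\kappa_{L,B}(\xi)|\le|\ft\kappa_{L,B}(0)|\,e^{-cL^2|\xi|^2/\jb B^2},\qquad|\ft\kappa_{L,B}(0)|\sim\iota(B).
\end{equation}
Poisson summation then gives
\begin{equation}\label{G2}
|\F\kappa_{L,B}(\xi)|\les\iota(B)\,e^{-cL^2|\xi|_\T^2/\jb B^2}\qquad\text{if }\jb B\le2L.
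\end{equation}
Since $|\nabla\kappa_{L,B}(x)|\les\jb BL^{-d-1}e^{-c|x|^2/L^2}$, we also have
\begin{equation}\label{G3}
\sum_{n\in\Z^d}|\kappa_{L,B}(n)-\kappa_{L,B}(n-w)|\les|w|\,\jb BL^{-1},\qquad w\in\Z^d.
\end{equation}

For real $N\ge1$ and $t\in\R$, define
\[
g_{N,t}(x)=\kappa_{N,N^2tQ}(x)=N^{-d}e^{-2\pi Q(x)/N^2}e(tQ(x)),\qquad\gamma_N(t)=\sup_\xi|\F g_{N,t}(\xi)|.
\]
Then $\gamma_N(t)\le\|g_{N,t}\|_{\ell^1}\les1$, and \eqref{G2} shows that
\begin{equation}\label{G4}
\gamma_N(t)\les(1+N^2|t|)^{-\frac d2}\qquad\text{for }|t|\le N^{-1}.
\end{equation}
For a measurable set $E\subset\R$, put
\[
\TT_{N,E}f(x)=N^2\int_E|g_{N,t}*f(x)|\,dt.
\]
Interpolating between $\ell^1$ and $\ell^2$ for each $t$, we obtain
\begin{equation}\label{G5}
\|\TT_{N,E}\|_{\ell^p\to\ell^p}\les N^2\int_E\gamma_N(t)^{\frac2{p'}}dt,\qquad1<p\le2.
\end{equation}

Fix a constant $A\ge1$, and set
\[
\sigma=\frac1{4d},\qquad J_N=\{|t|\le AN^{a-1}\},\qquad\cen_N=\{|t|\le N^{\sigma-2}\}\subset J_N.
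\]
All our theorems rest on the next proposition.

\begin{proposition}\label{PROP:main}
Let $a\ge0$, $d>2(1+a)$, and $p_a<p\le2$. If $a>1$, assume that $Q\in\GG$.
\begin{itemize}
\item[(i)] The operator $\sup_N\TT_{N,\cen_N}$ is bounded on $\ell^p$.
\item[(ii)] The operator $\sup_N\TT_{N,J_N\setminus\cen_N}$ is bounded on $\ell^p$.
\item[(iii)] If $a\ne1$ or $Q$ is irrational, then the norm of $\sup_{N\ge N_0}\TT_{N,J_N\setminus\cen_N}$ on $\ell^p$ tends to $0$ as $N_0\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{THM:2} and \ref{THM:3}]
Call $\psi:\R\to\R$ \emph{admissible} if it is continuous and integrable and $\ft\psi$ has compact support. Given $\ld\ge1$, let $N$ be the dyadic number with $N^2\le\ld<4N^2$, and define
\begin{equation}\label{K1}
K_\ld^\psi(x)=N^{2-d}W_\ld^{-1}\,e^{-2\pi Q(x)/N^2}\,\psi\Big(\frac{Q(x)-\ld}{W_\ld}\Big).
\end{equation}
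For admissible $\psi$, Fourier inversion gives
\begin{equation}\label{K2}
K_\ld^\psi=N^2\int\ft\psi(W_\ld t)\,e(-\ld t)\,g_{N,t}\,dt.
\end{equation}
Since $W_\ld\sim N^{1-a}$, the integrand is supported in $J_N$ if $A$ is large enough.

Take an admissible $\psi\ge\ind_{[-1,1]}$. As $Q(n)\les N^2$ on $S_\ld$, we get
\[
\M_af\les\sup_\ld K_\ld^\psi*|f|\les\sup_N\TT_{N,J_N}|f|.
\]
(This way of bounding a supremum in $\ld$ goes back to \cite{Ma1}.) By Proposition \ref{PROP:main}, $\M_a$ is bounded on $\ell^p$ for $p_a<p\le2$.

The norm on $\ell^p$ of convolution with a nonnegative kernel equals the mass of the kernel. Hence the masses of our averages are uniformly bounded, so $\M_a$ is bounded on $\ell^\infty$. Interpolation gives all $p>p_a$.

Conversely, let $f=\ind_{\{0\}}$ and take $\ld=Q(x)$. Then $\M_af(x)\ges|x|^{-(d-1-a)}$ for large $x$, and this belongs to $\ell^p$ only if $p>p_a$.
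\end{proof}

\subsection{Mean values of Weyl sums}
Let $\Ld$ be a lattice in $\R^d\times\R^d$. For a subgroup $\Delta\subset\Ld$, let $\cov\Delta$ be its covolume in its linear span, with $\cov\{0\}=1$. Put
\[
\alpha(\Ld)=\max_{\Delta\subset\Ld}(\cov\Delta)^{-1}.
\]
We need two standard facts. First, if all nonzero vectors of $\Ld$ have length $\ges1$, then $\alpha(\Ld)\les1$ by Minkowski's theorem. Second, if $\mu_1,\dots,\mu_{2d}$ are the successive minima of $\Ld$, then the ball of radius $r$ about $0$ contains $\les\prod_i(1+r/\mu_i)$ points of $\Ld$ \cite{BHW}. Hadamard's inequality gives $\prod_{\mu_i\le1}\mu_i^{-1}\le\alpha(\Ld)$, and therefore
\begin{equation}\label{L1}
\sum_{v\in\Ld}e^{-c|v|^2}\les\alpha(\Ld).
\end{equation}
Define
\[
D_R(v,w)=(R^{-1}v,Rw),\qquad U_t(v,w)=(v,w+tv),\qquad\Ld_Q=M\Z^d\times\Z^d.
\]
Note that $D_RU_t=U_{R^2t}D_R$. The following form of Weyl differencing is classical.

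\begin{lemma}\label{LEM:Weyl}
In every dimension $d\ge1$, and for all $N\ge1$, $t\in\R$, and $x_0,\xi\in\R^d$,
\begin{align*}
\Big|N^{-d}\sum_{n\in\Z^d}e^{-2\pi Q(n-x_0)/N^2}e(tQ(n)-n\cdot\xi)\Big|^2
&\les N^{-d}\sum_{h,k\in\Z^d}e^{-c|h|^2/N^2-cN^2|tMh-k|^2}\\
&\les N^{-d}\alpha(D_NU_t\Ld_Q).
\end{align*}
\end{lemma}

\begin{proof}
Expand the square and call the two variables $l+h$ and $l$. We have
\[
Q(l+h-x_0)+Q(l-x_0)=\tfrac12Q(h)+2Q(l+\tfrac h2-x_0),\qquad Q(l+h)-Q(l)=Q(h)+l\cdot Mh.
\]
So the left-hand side is at most
\[
N^{-2d}\sum_he^{-\pi Q(h)/N^2}\Big|\sum_le^{-4\pi Q(l+\frac h2-x_0)/N^2}e(t\,l\cdot Mh)\Big|.
\]
Poisson summation in $l$ gives the first inequality. The second is \eqref{L1}.
\end{proof}

\begin{lemma}\label{LEM:avg}
For every $\eps>0$, every $R\ge1$, and every lattice $\Ld\subset\R^d\times\R^d$,
\[
\int_{-1}^1\alpha(D_RU_t\Ld)^{\frac2d}\,dt\le C_{d,\eps}\,R^\eps\,\alpha(\Ld)^{\frac2d}.
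\]
\end{lemma}

This lemma is a weak form of a theorem of G\"otze and Margulis \cite{BGHM}. We prove it in Appendix \ref{SEC:A}.

\begin{proposition}\label{PROP:mean}
For every $\eps>0$ and all real $N\ge1$,
\begin{align}
\int_{|t|\le A}\gamma_N(t)^{\frac4d}\,dt&\les N^{-2+\eps},\label{M1}\\
\int_{N^{-1}\le|t|\le T}\gamma_N(t)^{\frac4d}\,dt&\les TN^{-2+\eps}\qquad(N^{-1}\le T\le A).\label{M2}
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{LEM:Weyl}, $\gamma_N(t)^{4/d}\les N^{-2}\alpha(D_NU_t\Ld_Q)^{2/d}$. Since $\alpha(U_{t_0}\Ld_Q)\les1$ for $|t_0|\le A$, the estimate \eqref{M1} follows from Lemma \ref{LEM:avg}. This also gives \eqref{M2} for $T\ge1$.

By a dyadic decomposition, it remains to prove the bound in \eqref{M2} for the region $\frac T2\le|t|\le T$, where $N^{-1}\le T\le1$. For $t_0$ in this region, consider
\[
\Ld'=D_{1/T}U_{t_0}\Ld_Q=\big\{\big(TMh,\ T^{-1}(t_0Mh+k)\big):h,k\in\Z^d\big\}.
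\]
Suppose a vector of $\Ld'$ has length less than $\frac12$. Then $|t_0Mh|<\frac12$ and $|t_0Mh+k|<\frac12$, so $k=0$. Its length is then at least $\frac12|Mh|$. Thus all nonzero vectors of $\Ld'$ have length $\ges1$, and $\alpha(\Ld')\les1$.

Since $D_NU_{t_0+yT^2}\Ld_Q=D_{NT}U_y\Ld'$, Lemma \ref{LEM:avg} yields
\[
\int_{|t-t_0|\le T^2}\gamma_N(t)^{\frac4d}\,dt\les T^2N^{-2+\eps}.
\]
The region is covered by $O(T^{-1})$ such intervals.
\end{proof}

\begin{remark}
If $Q$ is diagonal, then $\gamma_N$ is a product of $d$ one-dimensional factors. H\"older's inequality reduces \eqref{M1} to the fourth moment of each factor, as in \cite[Section 2]{GOW}. In Appendix \ref{SEC:A}, H\"older's inequality is applied instead to the linear factors of a polynomial.
\end{remark}

\subsection{The case $a\ne1$}
Here we prove parts (ii) and (iii) of Proposition \ref{PROP:main} for $a<1$, and reduce the case $a>1$ to the case $a=1$. The hypothesis $p>p_a$ is equivalent to $\frac d{p'}>1+a$.

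\medskip
\noindent{\bf Case 1:} $0\le a<1$.

By \eqref{G4} and \eqref{G5}, the region $N^{\sigma-2}<|t|\le N^{-1}$ contributes an operator of norm $\les N^{-\sigma(\frac d{p'}-1)}$. On the region $N^{-1}\le|t|\le AN^{a-1}$, we use \eqref{M2}. We combine it with $\gamma_N\les1$ if $\frac2{p'}\ge\frac4d$, and with H\"older's inequality otherwise. The resulting norm is
\[
\les N^{a-1+\eps}+N^{1+a-\frac d{p'}+\eps}.
\]
For small $\eps$, all these exponents are negative. Summing over $N$ proves (ii) and (iii).

\medskip
\noindent{\bf Case 2:} $a>1$.

Let $\GG$ be the set of irrational positive definite forms such that, for every $\eps>0$,
\begin{equation}\label{M3}
\int_{1\le|t|\le T}\gamma_N(t)^2\,dt\le C_{Q,\eps}\,TN^{-d+\eps}\qquad\text{for all dyadic }N\text{ and }1\le T\le N^d.
\end{equation}
We check that $\GG$ has full measure by averaging over the coefficients, a device used for long-time Strichartz estimates in \cite{DGG}.

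Let $|t|\ge1$ and $h\in\Z^d\setminus\{0\}$, and choose $i$ with $h_i\ne0$. The function $\vartheta(y)=\sum_{k\in\Z}e^{-cN^2(y-k)^2}$ has period $1$ and mean $\les N^{-1}$. We integrate $\prod_j\vartheta(t(Mh)_j)$ over the entries $M_{jl}\in[-C_0,C_0]$, $j\le l$. Only the $i$th factor depends on $M_{ii}$, and we integrate in this variable first. For $j\ne i$, among the remaining factors only the $j$th depends on $M_{ij}$, and we integrate in these variables next. Since $|th_i|\ge1$, each step gives a factor $\les N^{-1}$. The term $h=0$ in Lemma \ref{LEM:Weyl} contributes $O(N^{-d})$. Hence
\[
\int_{C_0^{-1}\le M\le C_0}\gamma_N(t)^2\,dM\les N^{-d},\qquad|t|\ge1.
\]
The same bound holds for the integral over diagonal $M$, by the one-dimensional case applied to each factor of $\gamma_N$. It follows that
\[
\sum_N\ \sum_{\substack{1\le T\le N^d\\T\text{ dyadic}}}N^{d-\eps}T^{-1}\int_{1\le|t|\le T}\gamma_N(t)^2\,dt
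\]
is integrable in $M$, and so is finite almost everywhere, in both settings. Let $\eps\to0$ and $C_0\to\infty$ along sequences. As almost every form in either setting is irrational, the claim follows.

Now let $Q\in\GG$. By \eqref{G5}, \eqref{M3}, and H\"older's inequality, the region $1\le|t|\le AN^{a-1}$ contributes an operator of norm $\les N^{1+a-\frac d{p'}+\eps}$, which is summable in $N$. Since $d\ge5$, $p>p_1$, and $Q$ is irrational, the region $[-1,1]\setminus\cen_N$ is covered by the case $a=1$.

\section{Maximal estimates: Part 2}\label{SEC:3}

This section proves part (i) of Proposition \ref{PROP:main}, and parts (ii) and (iii) for $a=1$. Throughout, $d\ge3$.

\subsection{Major and minor arcs}
Let $P$ be a quadratic form with rational coefficients. Let $q=q(P)$ be the least positive integer such that the polynomial $qP$ has integer coefficients. Then $e(P(n))$ is $q\Z^d$-periodic. Define
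\[
G(P,b)=q^{-d}\sum_{n\in(\Z/q\Z)^d}e\Big(P(n)-\frac{b\cdot n}q\Big),\qquad G(P)=\max_{b\in\Z^d}|G(P,b)|.
\]
For a Schwartz function $\Phi$, Poisson summation gives
\begin{equation}\label{P1}
\F[e(P)\Phi](\xi)=\sum_{b\in\Z^d}G(P,b)\,\ft\Phi\Big(\xi-\frac bq\Big).
\end{equation}
We also have
\begin{equation}\label{P2}
q^{-\frac d2}\le G(P)\le\min\big(1,(2/q)^{\frac12}\big).
\end{equation}
The lower bound is Parseval's identity. For the upper bound, let $\mathsf H$ be the Hessian of $qP$, an integer matrix, and let $r$ be the order of its image in $(\Z/q\Z)^d$. Squaring the sum gives $|G(P,b)|^2\le q^{-d}\#\ker\mathsf H=r^{-1}$. Since $r\mathsf H\equiv0\pmod q$, the form $2rP$ has integer coefficients, so $2r\ge q$.

The major arc attached to $P$ is
\[
\Maj_N(P)=\{t\in[-A,A]:\ \|tQ-P\|\le N^{\sigma-2}\}\qquad\text{if }q(P)\le N^\sigma,
\]
and $\Maj_N(P)=\emptyset$ otherwise. Its length is at most $2N^{\sigma-2}$, and $\Maj_N(0)=\cen_N$. Put
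\[
\mino_N=[-A,A]\setminus\bigcup_P\Maj_N(P),\qquad\PP=\{P:\ \Maj_N(P)\ne\emptyset\text{ for some dyadic }N\}.
\]

\begin{proposition}\label{PROP:arcs}
\textup{(i)} Let $\frac d{d-1}<p\le2$. Uniformly in $P$,
\[
\Big\|\sup_N\TT_{N,\Maj_N(P)}f\Big\|_{\ell^p}\les G(P)^{\frac2{p'}}\|f\|_{\ell^p}.
\]
\textup{(ii)} If $s>\frac4d$, then $\sum_{P\in\PP}G(P)^s\les1$.

\smallskip
\noindent\textup{(iii)} Let $\sigma'=\frac\sigma{2d(d+1)}$. Then $\gamma_N(t)\les N^{-\sigma'}$ for $t\in\mino_N$.
\end{proposition}

Before proving this, we use it to finish the proof of Proposition \ref{PROP:main}. Part (i) of that proposition is the case $P=0$ of Proposition \ref{PROP:arcs} (i), because $p_a\ge\frac d{d-1}$.

Now let $a=1$, so that $J_N=[-A,A]$ and $s:=\frac2{p'}>\frac4d$. By \eqref{G5}, \eqref{M1}, and Proposition \ref{PROP:arcs} (iii),
\[
\|\TT_{N,\mino_N}\|_{\ell^p\to\ell^p}\les N^{\eps-\sigma'(s-\frac4d)}\les N^{-c}.
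\]
Let $\PP(N_0)$ be the set of $P\ne0$ with $\Maj_N(P)\ne\emptyset$ for some $N\ge N_0$. By Proposition \ref{PROP:arcs} (i),
\[
\Big\|\sup_{N\ge N_0}\TT_{N,J_N\setminus\cen_N}\Big\|_{\ell^p\to\ell^p}\les N_0^{-c}+\sum_{P\in\PP(N_0)}G(P)^s.
\]
The right-hand side is bounded by Proposition \ref{PROP:arcs} (ii), which proves Proposition \ref{PROP:main} (ii). If $Q$ is irrational, every rational $P\ne0$ has positive distance from $\R Q$. Hence $\PP(N_0)$ decreases to the empty set, and the right-hand side tends to $0$. This proves Proposition \ref{PROP:main} (iii).

\subsection{Proof of Proposition \ref{PROP:arcs} (i)}
Fix $P$, and write $q=q(P)$. Only scales $N\ge q^{4d}$ occur. For $t\in\Maj_N(P)$, put
\[
B=B_{N,t}=N^2(tQ-P),\qquad L=N/q.
\]
Then $\|B\|\le N^\sigma\le L$ and $g_{N,t}=e(P)\,\kappa_{N,B}$. We first bound a model operator with no arithmetic factor.

\begin{lemma}\label{LEM:model}
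For $\frac d{d-1}<p\le2$, the operator
\[
F\mapsto\sup_NN^2\int_{\Maj_N(P)}|\kappa_{L,B}*F|\,dt
\]
is bounded on $\ell^p$, uniformly in $P$.
\end{lemma}

\begin{proof}
For dyadic $H\ge1$, let
\[
E_{N,H}=\{t\in\Maj_N(P):\ (2H)^{-1}<\iota(B)\le H^{-1}\},
\]
and let $\mathcal S_H$ be the operator in the statement with $\Maj_N(P)$ replaced by $E_{N,H}$. The eigenvalues of $B$ are $N^2(t-\theta_j)$, where $\theta_j$ are the eigenvalues of $P$. If $t\in E_{N,H}$, then $N^2|t-\theta_j|\le(2H)^{2/d}$ for some $j$. Also $\jb B\le\iota(B)^{-2}$. Therefore
\begin{equation}\label{Q1}
N^2|E_{N,H}|\les H^{\frac2d},\qquad\jb B\les H^2\quad\text{on }E_{N,H}.
\end{equation}
Let $\mathcal H$ be the Hardy--Littlewood maximal operator on $\Z^d$. Since $|\kappa_{L,B}|=\kappa_{L,0}$, we have $\mathcal S_HF\les H^{2/d}\mathcal HF$. So $\mathcal S_H$ is of weak type $(1,1)$ with constant $\les H^{2/d}$.

For the $\ell^2$ bound, we subtract a multiple of the positive kernel. For $t\in E_{N,H}$, let
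\[
r_{N,t}=\kappa_{L,B}-\beta\,\kappa_{L,0},\qquad\beta=\frac{\F\kappa_{L,B}(0)}{\F\kappa_{L,0}(0)}.
\]
We have $\F\kappa_{L,0}(0)\sim1$, so $|\beta|\les H^{-1}$ by \eqref{G2}. Moreover, $\F r_{N,t}(0)=0$ and $\sum_n|n|\,|r_{N,t}(n)|\les L$. Together with \eqref{G2} and \eqref{Q1}, this gives
\[
|\F r_{N,t}(\xi)|\les\min\Big(L|\xi|_\T,\ \frac1H,\ \frac H{L|\xi|_\T}\Big).
\]
As $L$ runs through a geometric progression with ratio $2$,
\begin{equation}\label{Q2}
\sum_N\sup_{t\in E_{N,H}}|\F r_{N,t}(\xi)|^2\les H^{-2}\log(2H).
\end{equation}
By the Cauchy--Schwarz inequality in $t$ and \eqref{Q1},
\[
\mathcal S_HF\les H^{\frac2d-1}\mathcal HF+H^{\frac1d}\Big(\sum_NN^2\int_{E_{N,H}}|r_{N,t}*F|^2\,dt\Big)^{\frac12}.
\]
Plancherel's theorem, \eqref{Q1}, and \eqref{Q2} now give $\|\mathcal S_H\|_{\ell^2\to\ell^2}\les H^{\frac2d-1}\log(2H)$. By the Marcinkiewicz interpolation theorem,
\[
\|\mathcal S_H\|_{\ell^p\to\ell^p}\les H^{\frac2d-\frac2{p'}}\log(2H).
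\]
This is summable in $H$, because $p'<d$.
\end{proof}

Next, we separate the arithmetic factor. Fix a Schwartz function $\varphi$ with $\ft\varphi(0)=1$ and $\ft\varphi$ supported in $(-\frac12,\frac12)^d$. Then $\sum_{m\in\Z^d}\varphi(y-m)=1$ for all $y$. Let
\[
\Gamma(n)=q^{-d}\varphi(n/q)\,e(P(n)).
\]
Clearly $\|\Gamma\|_{\ell^1}\les1$. By \eqref{P1}, $\F\Gamma(\xi)=\sum_bG(P,b)\ft\varphi(q\xi-b)$, and the terms have disjoint supports. Hence $|\F\Gamma|\les G(P)$, and interpolation gives
\begin{equation}\label{Q3}
\|\Gamma*f\|_{\ell^p}\les G(P)^{\frac2{p'}}\|f\|_{\ell^p}.
\end{equation}

Define
\[
\widetilde g_{N,t}(n)=\sum_{m\in\Z^d}\kappa_{L,B}(m)\,\Gamma(n-qm)=e(P(n))\sum_{m\in\Z^d}\kappa_{N,B}(qm)\,\varphi\Big(\frac nq-m\Big).
\]
The second equality uses $\kappa_{L,B}(m)=q^d\kappa_{N,B}(qm)$ and the periodicity of $e(P)$. On a coset $x_0+q\Z^d$, the function $\widetilde g_{N,t}*f$ is the convolution of $\kappa_{L,B}$ with $m\mapsto(\Gamma*f)(x_0+qm)$. Applying Lemma \ref{LEM:model} on each coset and then \eqref{Q3}, we obtain
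\begin{equation}\label{Q4}
\Big\|\sup_NN^2\int_{\Maj_N(P)}|\widetilde g_{N,t}*f|\,dt\Big\|_{\ell^p}\les G(P)^{\frac2{p'}}\|f\|_{\ell^p}.
\end{equation}

It remains to compare $g_{N,t}$ with $\widetilde g_{N,t}$. Since the translates of $\varphi$ sum to $1$,
\[
|g_{N,t}(n)-\widetilde g_{N,t}(n)|\le\sum_{w\in\Z^d}|\varphi(w/q)|\,|\kappa_{N,B}(n)-\kappa_{N,B}(n-w)|.
\]
By \eqref{G3}, we get $\|g_{N,t}-\widetilde g_{N,t}\|_{\ell^1}\les q^{d+1}\jb BN^{-1}\les N^{(d+2)\sigma-1}$. Recall that $N^2|\Maj_N(P)|\le2N^\sigma$, and note that $(d+3)\sigma\le\frac12$. So the total error is an operator of norm
\[
\les\sum_{N\ge q^{4d}}N^{-\frac12}\les q^{-2d}\le G(P)^{\frac2{p'}},
\]
where the last step is \eqref{P2}. Together with \eqref{Q4}, this proves Proposition \ref{PROP:arcs} (i).

\subsection{Proof of Proposition \ref{PROP:arcs} (ii)}
For dyadic $R\ge1$, let $\PP_R=\{P\in\PP:R\le q(P)<2R\}$. We claim that, for every $\eps>0$,
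\begin{equation}\label{R1}
\sum_{P\in\PP_R}G(P)^{\frac4d}\les R^\eps.
\end{equation}
Given the claim, \eqref{P2} yields $\sum_{P\in\PP_R}G(P)^s\les R^{\eps-\frac12(s-\frac4d)}$, and we sum in $R$.

Every $P\in\PP$ satisfies $\|P\|\le A+1$. Hence $\#\PP_R\les1$ for bounded $R$, and we may assume that $R$ is large. We use the single auxiliary scale
\[
L=R^{2d}.
\]
Let $P\in\PP_R$ and $q=q(P)$. There are $N\ge q^{4d}\ge L^2$ and $t_P\in[-A,A]$ with
\[
\|t_PQ-P\|\le N^{\sigma-2}\le N^{-1}\le L^{-2}.
\]
Let $I_P=[t_P-L^{-2},t_P+L^{-2}]$. These intervals are pairwise disjoint. Indeed, if $I_P$ meets $I_{P'}$, then $\|P-P'\|\le4L^{-2}$, whereas distinct forms in $\PP_R$ satisfy $\|P-P'\|\ges R^{-2}$.

For $t\in I_P$, the form $B=L^2(tQ-P)$ has $\|B\|\le2$, and $g_{L,t}=e(P)\kappa_{L,B}$. Choose $b_0$ with $|G(P,b_0)|=G(P)$, and evaluate \eqref{P1} at $\xi=b_0/q$. By \eqref{G1},
\[
\gamma_L(t)\ge G(P)\,|\ft\kappa_{L,B}(0)|\Big(1-\sum_{b\ne0}e^{-cL^2|b|^2/q^2}\Big)\ges G(P),
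\]
since $L/q$ is large. Applying \eqref{M1} with $A+1$ in place of $A$, we conclude that
\[
L^{-2}\sum_{P\in\PP_R}G(P)^{\frac4d}\les\int_{|t|\le A+1}\gamma_L(t)^{\frac4d}\,dt\les L^{-2+\eps}.
\]
As $L$ is a fixed power of $R$, this proves \eqref{R1}.

\subsection{Proof of Proposition \ref{PROP:arcs} (iii)}
We may assume that $N$ is large. Let $H=N^{\sigma'}$, and suppose that $|t|\le A$ and $|\F g_{N,t}(\xi)|\ge H^{-1}$ for some $\xi$. We show that $t\notin\mino_N$.

Let $v$ be one of the $\frac{d(d+1)}2$ vectors $e_i$ and $e_i+e_j$ with $i<j$, where $e_1,\dots,e_d$ is the standard basis. Partition $\Z^d$ into lines $n_0+\Z v$. On such a line,
\[
Q(n_0+lv)=Q(v)(l-l_0)^2+Q_0
\]
for some real $l_0$ and $Q_0\ge0$ depending on the line. Since $\|g_{N,t}\|_{\ell^1}\les1$, the weights $e^{-2\pi Q_0/N^2}$ of the lines sum to $O(N^{d-1})$. Hence, for some real $l_0$ and $\xi_0$,
\[
\Big|N^{-1}\sum_{l\in\Z}e^{-2\pi Q(v)(l-l_0)^2/N^2}e\big(tQ(v)l^2-l\xi_0\big)\Big|\ges H^{-1}.
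\]
Apply Lemma \ref{LEM:Weyl} in dimension one, with $M$ replaced by $\nu=2Q(v)\sim1$. We find that the planar lattice
\[
\big\{\big(\nu h/N,\ N(t\nu h+k)\big):h,k\in\Z\big\}
\]
has $\alpha\ges NH^{-2}$, which is large. Its covolume is $\nu\sim1$, so it contains a nonzero vector of length $\les H^2N^{-1}$. This vector has $h\ne0$, since otherwise its length is at least $N$. Thus
\[
1\le|h|\les H^2,\qquad\Big|tQ(v)+\frac k{2h}\Big|\les H^2N^{-2}.
\]

Let $P$ be the quadratic form that takes the value $-\frac k{2h}$ at $v$, for each of our vectors $v$. The coefficients of any quadratic form are fixed integer combinations of its values at these vectors. Therefore
\[
q(P)\les H^{d(d+1)}=N^{\frac\sigma2},\qquad\|tQ-P\|\les N^{2\sigma'-2}.
\]
For large $N$, this means that $t\in\Maj_N(P)$. The proofs of Propositions \ref{PROP:arcs} and \ref{PROP:main} are complete.

\section{The pointwise ergodic theorem}\label{SEC:4}

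We prove Theorem \ref{THM:4}. Since $\mu$ is finite, we may assume that $p_a<p\le2$. For a summable kernel $K$, write $Kf(x)=\sum_nK(n)f(\tau_nx)$. By Calder\'on's transference principle \cite{Ca}, the $\ell^p$ bounds for $\M_a$ and for the operators in Proposition \ref{PROP:main} hold for the corresponding operators on $L^p(X)$. (To apply the principle, restrict to finitely many scales and truncate the Gaussian kernels.)

\subsection{Smooth shells}
Let $\psi$ be admissible. Split $K_\ld^\psi=K_\ld'+K_\ld''$, where $K'_\ld$ is the part of the integral \eqref{K2} over $\cen_N$. By Proposition \ref{PROP:main} (iii), the $L^p$ norm of $\sup_{\ld\ge N_0^2}|K_\ld''f|$ tends to $0$ as $N_0\to\infty$. Hence, for every action and every $f\in L^p(X)$,
\begin{equation}\label{E1}
K_\ld''f\to0\quad\text{almost everywhere}.
\end{equation}

Suppose that $f=u-u\circ\tau_{e_j}$ with $u$ bounded. We call such an $f$ a coboundary. Summation by parts and \eqref{G3} give $|g_{N,t}f|\les N^{\sigma-1}\|u\|_\infty$ for $t\in\cen_N$. Therefore $|K'_\ld f|\les N^{2\sigma-1}\|u\|_\infty$, and \eqref{E1} shows that
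\begin{equation}\label{E2}
K_\ld^\psi f\to0\quad\text{almost everywhere, for every coboundary }f.
\end{equation}

Next, we compute the mass of $K_\ld^\psi$. Applying \eqref{E1} to a one-point space gives $\sum_nK_\ld''(n)\to0$. By \eqref{G1} and Poisson summation,
\[
\F g_{N,t}(0)=\ft g_{N,t}(0)+O(N^{-1})\quad\text{on }\cen_N,\qquad N^2\int_{\R\setminus\cen_N}|\ft g_{N,t}(0)|\,dt\les N^{-\sigma(\frac d2-1)}.
\]
It follows that $\sum_nK_\ld^\psi(n)=\int_{\R^d}K_\ld^\psi\,dx+o(1)$.

The push-forward of Lebesgue measure under $Q$ is $c_Qy^{\frac d2-1}dy$ on $(0,\infty)$, for some $c_Q>0$. Let $\omega(y)=e^{-2\pi y}y^{\frac d2-1}$ for $y>0$, and $\omega(y)=0$ otherwise. This function is bounded and uniformly continuous, and $\omega\sim1$ on $[1,4]$. Since $W_\ld/N^2\to0$,
\begin{equation}\label{E3}
\begin{aligned}
\sum_nK_\ld^\psi(n)&=c_Q\int\psi(y)\,\omega\Big(\frac{\ld+W_\ld y}{N^2}\Big)dy+o(1)\\
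&=c_Q\,\omega\Big(\frac\ld{N^2}\Big)\int\psi+o(1).
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{THM:4}}
Let $K_\ld^0$ be the kernel \eqref{K1} with $\psi=\ind_{[-1,1]}$. For each $\eta>0$, there are admissible functions
\[
\psi^-\le\ind_{[-1,1]}\le\psi^+\qquad\text{with}\qquad\int(\psi^+-\psi^-)\le\eta;
\]
see \cite{Va}. By \eqref{E3},
\[
\limsup_{\ld\to\infty}\|K_\ld^{\psi^+}-K_\ld^0\|_{\ell^1}\le\limsup_{\ld\to\infty}\sum_n\big(K_\ld^{\psi^+}-K_\ld^{\psi^-}\big)(n)\les\eta.
\]
Letting $\eta\to0$ along a sequence, we see that \eqref{E2} and \eqref{E3} also hold for $K_\ld^0$.

The kernel $K_\ld^0$ is supported on $S_\ld$. There it equals $(1+o(1))N^{2-d}W_\ld^{-1}e^{-2\pi\ld/N^2}$, uniformly. Hence \eqref{E3} gives
\[
\#S_\ld=(2c_Q+o(1))\,W_\ld\ld^{\frac d2-1}.
\]
Likewise, \eqref{E2} shows that the averages of a coboundary over $S_\ld$ tend to $0$ almost everywhere. The averages of an invariant function equal that function.

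Thus the theorem holds on the span of the coboundaries and the bounded invariant functions. This span is dense in $L^2(X)$ by von Neumann's decomposition, and hence in $L^p(X)$. For large $\ld$, the averages are dominated by the transferred version of $\M_a$, which is bounded on $L^p(X)$. Therefore the convergence extends to every $f\in L^p(X)$. \qed

\appendix

\section{On the lattice estimate in Lemma \ref{LEM:avg}}\label{SEC:A}

The argument follows the method of Eskin, Margulis, and Mozes \cite{EMM}, as applied to quadratic forms in \cite{BGHM}. We include it to keep the paper self-contained. Constants in this appendix depend only on $d$ unless indicated.

\medskip
\noindent{\bf Step 1: one vector.} We claim that, for $0\le i\le2d$, $0\ne v\in\bigwedge^i\R^{2d}$, and $R\ge1$,
\begin{equation}\label{A1}
\frac12\int_{-1}^1|D_RU_tv|^{-\frac2d}\,dt\le C_1|v|^{-\frac2d},
\end{equation}
where $C_1$ does not depend on $R$.

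The maps $D_R$ and $U_t$ come from the action of $\mathrm{SL}_2(\R)$ on $\R^d\otimes\R^2$. On $\bigwedge^i\R^{2d}$, the eigenvalues of $D_R$ are of the form $R^m$ with $|m|\le d$. So this space is a sum of irreducible representations of highest weight $k\le d$. Passing to the largest component of $v$, we may work in one of them.

The case $k=0$ is trivial. Otherwise we use the model in which $v$ is a polynomial of degree at most $k$ and
\[
(D_RU_tv)(x)=R^kv(R^{-2}x+t).
\]
If $v(x)=v_0\prod_{j=1}^m(x-z_j)$, then $|v|\sim|v_0|\prod_j(1+|z_j|)$. In the same way,
\[
|D_RU_tv|\sim R^k|v_0|\prod_{j=1}^m\big(R^{-2}+|t-z_j|\big).
\]
Let $t_j$ be the point of $[-1,1]$ nearest to $z_j$ for $j\le m$, and let $t_j=0$ for $m<j\le k$. Treating $|z_j|\le2$ and $|z_j|>2$ separately, we get
\[
|D_RU_tv|\ges|v|\prod_{j=1}^k\big(R^{-1}+R|t-t_j|\big),\qquad|t|\le1.
\]
Now apply H\"older's inequality to the $k$ factors. Since $y^{-2k/d}\le1+y^{-2}$ for $y>0$ and $\int_\R(R^{-1}+R|t|)^{-2}dt=2$, we obtain \eqref{A1}.

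\medskip
\noindent{\bf Step 2: one step.} Let $\alpha_i(\Ld)$ be the maximum of $(\cov\Delta)^{-1}$ over subgroups of rank $i$. It is attained at a primitive subgroup, that is, at the intersection of $\Ld$ with a subspace. Fix $R\ge2$, and put
\[
\mathcal EF(\Ld)=\frac12\int_{-1}^1F(D_RU_t\Ld)\,dt.
\]
Let $\Omega=\Omega(R)\ge1$ bound the norms of $(D_RU_t)^{\pm1}$ on all exterior powers, for $|t|\le1$. We claim that, for $0<i<2d$,
\begin{equation}\label{A2}
\mathcal E\big(\alpha_i^{\frac2d}\big)\le C_1\alpha_i^{\frac2d}+\Omega^{\frac4d}\max_{1\le j\le\min(i,2d-i)}(\alpha_{i-j}\alpha_{i+j})^{\frac1d}.
\end{equation}

Let $\Delta$ be a primitive subgroup attaining $\alpha_i(\Ld)$. Suppose first that every other primitive $\Delta'$ of rank $i$ has $\cov\Delta'\ge\Omega^2\cov\Delta$. Then $D_RU_t\Delta$ attains $\alpha_i(D_RU_t\Ld)$ for all $|t|\le1$, and \eqref{A1} gives the first term in \eqref{A2}.

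Otherwise, some such $\Delta'$ has $\cov\Delta'<\Omega^2\cov\Delta$. The groups $\Delta\cap\Delta'$ and $\Delta+\Delta'$ have ranks $i-j$ and $i+j$ for some $j\ge1$. We use the standard inequality
\[
\cov(\Delta\cap\Delta')\,\cov(\Delta+\Delta')\le\cov\Delta\,\cov\Delta';
\]
see \cite[Lemma 5.6]{EMM}. It gives $\alpha_i^2\le\Omega^2\alpha_{i-j}\alpha_{i+j}$. Hence
\[
\alpha_i(D_RU_t\Ld)\le\Omega\,\alpha_i(\Ld)\le\Omega^2\big(\alpha_{i-j}(\Ld)\,\alpha_{i+j}(\Ld)\big)^{\frac12},
\]
and \eqref{A2} follows.

For $0<\eta<1$, let $F=\sum_{i=0}^{2d}\eta^{i(2d-i)}\alpha_i^{2/d}$. The concavity of $i(2d-i)$ gives
\[
\eta^{i(2d-i)}(\alpha_{i-j}\alpha_{i+j})^{\frac1d}\le\eta^{j^2}F\le\eta F.
\]
The functions $\alpha_0$ and $\alpha_{2d}$ are invariant under $D_RU_t$. Choosing $\eta=\eta(R)$ small, we deduce from \eqref{A2} that $\mathcal EF\le C_2F$, where $C_2$ does not depend on $R$.

\medskip
\noindent{\bf Step 3: iteration.} We have
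\[
D_RU_{t_n}\cdots D_RU_{t_1}=D_{R^n}U_{t_1+y},\qquad y=\sum_{j=2}^nR^{-2(j-1)}t_j,\qquad|y|\le\tfrac13.
\]
Integrating in $t_1$ first, we obtain
\[
\frac12\int_{-1/2}^{1/2}F(D_{R^n}U_t\Ld)\,dt\le\mathcal E^nF(\Ld)\le C_2^nF(\Ld).
\]
Given $\eps>0$, fix $R$ so large that $C_2\le R^\eps$. Then $F$ is comparable to $\alpha^{2/d}$, with constants depending on $d$ and $\eps$. Applying the last inequality to $U_{\pm1/2}\Ld$ proves Lemma \ref{LEM:avg} when the dilation parameter is a power of $R$. Any other parameter is within a factor $R$ of such a power, which changes $\alpha$ by a bounded factor. \qed

\begin{thebibliography}{99}

\bibitem{BG1} V.~Bentkus, F.~G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. 80 (1997), 101--125.

\bibitem{BG2} V.~Bentkus, F.~G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. 150 (1999), 977--1027.

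\bibitem{BHW} U.~Betke, M.~Henk, J.~M.~Wills, \emph{Successive-minima-type inequalities}, Discrete Comput. Geom. 9 (1993), 165--175.

\bibitem{Bo1} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{Bo2} J.~Bourgain, \emph{On Strichartz's inequalities and the nonlinear Schr\"odinger equation on irrational tori}, Ann. of Math. Stud. 163, Princeton Univ. Press, 2007, 1--20.

\bibitem{BGHM} P.~Buterus, F.~G\"otze, T.~Hille, G.~Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022), 857--961.

\bibitem{Ca} A.~P.~Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. 59 (1968), 349--353.

\bibitem{DGG} Y.~Deng, P.~Germain, L.~Guth, \emph{Strichartz estimates for the Schr\"odinger equation on irrational tori}, J. Funct. Anal. 273 (2017), 2846--2869.

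\bibitem{EMM} A.~Eskin, G.~Margulis, S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.

\bibitem{Go} F.~G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004), 195--226.

\bibitem{GOW} Z.~Guo, T.~Oh, Y.~Wang, \emph{Strichartz estimates for Schr\"odinger equations on irrational tori}, Proc. Lond. Math. Soc. 109 (2014), 975--1013.

\bibitem{HNW} M.~Hormozi, J.~Niksi\'nski, B.~Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{Hu} K.~Hughes, \emph{$\ell^p$-improving for discrete spherical averages}, arXiv:1804.09260.

\bibitem{Io} A.~D.~Ionescu, \emph{An endpoint estimate for the discrete spherical maximal function}, Proc. Amer. Math. Soc. 132 (2004), 1411--1417.

\bibitem{ILMS} A.~Iosevich, B.~Langowski, M.~Mirek, T.~Z.~Szarek, \emph{Lattice points problem, equidistribution and ergodic theorems for certain arithmetic spheres}, arXiv:2106.12015.

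\bibitem{KLM} R.~Kesler, M.~T.~Lacey, D.~Mena, \emph{Sparse bounds for the discrete spherical maximal function}, arXiv:1810.02240.

\bibitem{LMNW} N.~Lyall, \'A.~Magyar, A.~Newman, P.~Woolfitt, \emph{The discrete spherical maximal function: a new proof of $\ell^2$-boundedness}, arXiv:2301.11352.

\bibitem{Ma1} \'A.~Magyar, \emph{$L^p$-bounds for spherical maximal operators on $\Z^n$}, Rev. Mat. Iberoamericana 13 (1997), 307--317.

\bibitem{Ma2} \'A.~Magyar, \emph{Diophantine equations and ergodic theorems}, Amer. J. Math. 124 (2002), 921--953.

\bibitem{MSW} \'A.~Magyar, E.~M.~Stein, S.~Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. 155 (2002), 189--208.

\bibitem{St} E.~M.~Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

\bibitem{Va} J.~D.~Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985), 183--216.

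\end{thebibliography}

\end{document}
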